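\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Total width of Hofstadter-type spectra in lateral superlattices with
higher harmonics: two harmonics preserve criticality, three need not}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when higher harmonics of a magnetic and electric modulation
preserve the vanishing total width of Hofstadter's spectrum. For square
symmetry and two harmonics, of any strength and relative phase, we prove that
the spectrum of the generalized Harper equation is a Cantor set of measure zero
at every irrational flux. Neither hypothesis can be dropped. A mismatch of the
phases along the two axes, or a suitable third harmonic, produces spectrum of
positive measure at uncountably many irrational fluxes, with subband velocities
that are not suppressed.
\end{abstract}
\maketitle

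A weak two-dimensional (2D) modulation splits each Landau level into subbands
whose arrangement depends on the inverse flux ratio $\alpha=\Phi_0/\Phi$. Here
$\Phi$ is the flux through a unit cell and $\Phi_0$ is the flux quantum. For a
cosine modulation of equal strength in both directions one obtains Hofstadter's
butterfly~\cite{Hof}. This spectrum is critical: at every irrational $\alpha$ it
is a Cantor set of measure zero~\cite{LastAK}. The subbands at nearby rational
$\alpha$ are correspondingly flat, which is the usual explanation for the
suppression of the band conductivity in 2D superlattices~\cite{PG}.

Gerhardts, Pfannkuche, and Gudmundsson (GPG)~\cite{GPG} showed that a combined
magnetic and electric modulation leads to Harper's equation with second
harmonics and complex coefficients. Their computed spectra depend on the
relative phase of the two harmonics, but keep a similar gap structure. GPG
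inferred that the band conductivity should remain suppressed, and they expected
the same for further harmonics. The case of real coefficients has also been
studied numerically as a self-dual quasiperiodic chain~\cite{Vu}.

The rigorous results known to us do not decide these questions. The analysis of
Helffer and Sj\"ostrand~\cite{HS} covers small Fourier-invariant perturbations
of Harper's operator, for $\alpha$ with only large continued-fraction
coefficients. For the extended Harper model the couplings with zero-measure
spectrum are known completely~\cite{EHM,BJK}, and unequal diagonal hoppings can
give positive measure even at self-dual couplings. That model, however, is a
three-term recursion without second harmonics along the axes. Ge, Jitomirskaya,
and You~\cite{GJY} obtain Cantor spectrum at all irrational $\alpha$ for an open
class of potentials, with a pure cosine in the other direction. Positive measure
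is also known for strongly anisotropic modulations~\cite{DSS}. We will settle
the square-symmetric model of GPG for all values of its parameters, and then
show that the conclusion fails just outside this model.

Let $U$ and $V$ be unitary operators with $VU=e^{2\pi i\alpha}UV$. For a real
trigonometric polynomial $f(x)=\sum f_me^{imx}$ we write $f(U)=\sum f_mU^m$.
Within one Landau level, a modulation with harmonics along the two axes gives
\begin{equation}
H=f(U)+g(V). \label{ham}
\end{equation}
If $V$ is the shift and $U$ is multiplication by $e^{i(\theta+2\pi\alpha n)}$,
the eigenvalue equation reads
\begin{equation}
f(\theta+2\pi\alpha n)\,c_n+\sum_m g_m\,c_{n+m}=E\,c_n . \label{harper}
\end{equation}
We denote by $\sigma_\alpha$ the union of the spectra over $\theta$, and by
$|\sigma_\alpha|$ its Lebesgue measure. The set $\sigma_\alpha$ is continuous in
$\alpha$ in the Hausdorff metric~\cite{cont}, and therefore
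\begin{equation}
|\sigma_\alpha|\ \geq\ \limsup_{\alpha'\to\alpha}|\sigma_{\alpha'}| . \label{usc}
\end{equation}
For $\alpha=p/q$ in lowest terms, let $\hat U$ and $\hat V$ be the $q\times q$
clock and shift matrices. The subbands $E_j(\vec k)$ are the zeros of
\begin{equation}
D(E,\vec k)=\det\bigl[E-f(e^{ik_1}\hat U)-g(e^{ik_2}\hat V)\bigr]
=\sum_{a,b}D_{ab}(E)\,z^aw^b ,\qquad z=e^{iqk_1},\quad w=e^{iqk_2}. \label{det}
\end{equation}
As a measure of the band conductivity we use the mean square group velocity
${\cal V}(p/q)=q^{-1}\sum_j\langle|\nabla E_j|^2\rangle$, where
$\langle\cdot\rangle$ is the average over $\vec k$.

Translating or reflecting the argument of $f$ or of $g$, or exchanging $f$ and
$g$, changes neither $\sigma_\alpha$ nor ${\cal V}$. Indeed, these operations
are automorphisms or anti-automorphisms of the algebra of $U$ and $V$. For two
harmonics we may thus write
\begin{equation}
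f(x)=2|f_1|\cos x+2|f_2|\cos(2x+2\chi_x),\qquad
g(x)=2|g_1|\cos x+2|g_2|\cos(2x+2\chi_y).
\end{equation}
Equation~(\ref{harper}) is then the equation of GPG, and $\chi_\mu$ is their
phase $\Delta\chi_\mu$. Square symmetry in their sense means $f=g$.

We call $H$ {\em ballistic} if $|\sigma_{p/q}|$ and ${\cal V}(p/q)$ have a
positive lower bound on a set of rationals that contains $1/2$ and has no
isolated points. By Eq.~(\ref{usc}), $|\sigma_\alpha|$ obeys the same bound on
the closure of this set. The closure is perfect, so it contains uncountably many
irrational $\alpha$ in every neighborhood of $1/2$. Our results are the
following.

\medskip\noindent
(A) {\em Let $f$ have degree one or two, with arbitrary complex coefficients
$f_1,f_2$, and let $g(x)=f(\pm x+x_0)$. For every irrational $\alpha$,
$\sigma_\alpha$ is a Cantor set of measure zero. Moreover $|\sigma_{p/q}|\to0$
and ${\cal V}(p/q)\to0$ whenever $p/q\to\alpha$.}

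\medskip\noindent
(B) {\em There is $t_0>0$ with the following property. Let $|f_1|=|g_1|=1$ and
$|f_2|=|g_2|=t$, where $0<t<t_0$. Then $|\sigma_\alpha|=0$ for all irrational
$\alpha$ if and only if $\chi_x\equiv\pm\chi_y \pmod\pi$. For all other phases
$H$ is ballistic.}

\medskip\noindent
(C) {\em For small $\varepsilon\neq0$, $H$ is ballistic if $f=g$ is the
polynomial of degree three}
\begin{equation}
f(x)=\cos2x+\tfrac72\sin x+\bigl(\varepsilon\cos x-\tfrac14\sin x\bigr)\cos2x ,
\label{cubic}
\end{equation}
{\em or any polynomial of degree three sufficiently close to it.}
\medskip

The proofs use transfer matrices, which we set up for a general self-adjoint
recursion
\begin{equation}
\sum_{|m|\leq r}h_m(\theta+2\pi\alpha n)\,c_{n+m}=E\,c_n . \label{general}
\end{equation}
The $h_m$ are smooth and $2\pi$-periodic, they may depend smoothly on $\alpha$,
and $h_r$ has no zeros. Let $A(\theta)$ be the $2r\times2r$ one-step transfer
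matrix. For $\alpha=p/q$ let
$M(\theta)=A(\theta+2\pi(q-1)\alpha)\cdots A(\theta)$. The determinant of the
Bloch problem with multiplier $w$ is
\begin{equation}
D=\pm\prod_{n=0}^{q-1}h_r(\theta+2\pi\alpha n)\;w^{-r}\det[w-M(\theta)] ,
\label{dual}
\end{equation}
since both sides have the same leading coefficient in $w$ and the same zeros,
which are simple for generic coefficients. For real $E$ and $\theta$, $D$ is
real on $|w|=1$. The eigenvalues of $M$ are therefore symmetric under
$w\to1/\bar w$.

We begin with (A). We may take $g=f$, of degree $d\leq2$. Fix an irrational
$\alpha$ and a sequence $p/q\to\alpha$ with $q$ odd. Such a sequence exists
because consecutive continued-fraction denominators are coprime. For odd $q$,
\begin{equation}
D_{ab}=0\quad\mbox{unless}\quad ab=0 . \label{chambers}
\end{equation}
To see this, expand the determinant (\ref{det}) into products of $q$ factors. A
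factor carries at most two powers of $e^{\pm ik_1}$ or at most two powers of
$e^{\pm ik_2}$, and never both. A term with $ab\neq0$ would need at least
$(q+1)/2$ factors of each kind, which is impossible. Equation~(\ref{chambers})
extends Chambers' relation~\cite{Chambers} to second harmonics.

Following the idea of complex phases in Ref.~\cite{Avila}, we define
\begin{equation}
R_q(E,\vec y)=q^{-1}\langle\ln|D(E,\vec k-i\vec y)|\rangle .
\end{equation}
For real $E$ this function is convex and even in $\vec y$, so it is smallest at
$\vec y=0$. We will bound the increment
\begin{equation}
\Delta_q(E)=R_q\bigl(E,(\delta,\delta)\bigr)-R_q(E,0)\ \geq 0,\qquad\delta>0,
\end{equation}
from below on the spectrum, and its integral over $E$ from above.

The lower bound is
\begin{equation}
\liminf_{p/q\to\alpha}\Delta_q(E)\geq\delta\qquad\mbox{for every }E\in\sigma_\alpha .
\label{lower}
\end{equation}
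To prove it we recall some facts from Avila, Jitomirskaya, and Sadel~\cite{AJS}.
Let $L_1\geq\dots\geq L_{2d}$ be the Lyapunov exponents of $A(\theta-iy)$,
averaged over $\theta$, and let $L^l(\alpha,y)$ be the sum of the first $l$ of
them, with $L^0=0$. This sum is convex in $y$, and it is continuous in the
frequency at irrational $\alpha$ (their Theorem~1.5). Suppose that $\alpha$ is
irrational, that $L_d>L_{d+1}$ at $y=0$, and that $L^d$ is affine near $y=0$.
Then the transfer matrices have a dominated splitting with a $d$-dimensional
dominating part (their Theorem~1.2). Such a splitting persists under small
changes of $\alpha$ and $A$ (their Sec.~3).

By Mahler's inequality~\cite{Mahler}, the mean of $\ln|D|$ over a torus differs
from the logarithm of the largest term of $D$ by an amount that is bounded in
terms of the degree. Hence
\begin{equation}
R_q(E,\vec y)=\max_{a,b}\bigl[q^{-1}\ln|D_{ab}(E)|+ay_1+by_2\bigr]+O(1/q).
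\end{equation}
The numbers $q^{-1}\ln|D_{ab}|$ are bounded above, and $|D_{0d}|=|f_d|^q$. Every
subsequence thus has a further subsequence along which all of them converge in
$[-\infty,\infty)$, and $R_q$ tends to a finite maximum $R(\vec y)$ of affine
functions. Suppose the maximum at $\vec y=0$ is attained by some
$(a,b)\neq(0,0)$. By Eq.~(\ref{chambers}) and $|D_{ab}|=|D_{-a,-b}|$ we may
assume $a+b\geq1$. Then $R(\delta,\delta)\geq R(0)+\delta$, as required.

Otherwise $R$ is constant near $\vec y=0$, and we show that
$E\notin\sigma_\alpha$. Order the eigenvalues $\mu_j$ of $M(k_1-iy_1)$ by
decreasing modulus. Equation~(\ref{dual}) and Jensen's formula show that the
average of $\ln|D|$ over $k_2$ is
$q\ln|f_d|-dqy_2+\sum_j\ln\max(|\mu_j|,e^{qy_2})$. In the last sum we keep
$|\mu_j|$ for $j\leq l$ and $e^{qy_2}$ for $j>l$. Averaging over $k_1$ and
passing to the limit, we obtain
\begin{equation}
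R(\vec y)\ \geq\ \ln|f_d|+L^l(\alpha,y_1)+(d-l)\,y_2 . \label{jensen}
\end{equation}
The symmetry $w\to1/\bar w$ gives equality for $\vec y=0$, $l=d$, and it gives
$L_{d+1}=-L_d$ at $y_1=0$. The choice $l=d-1$, $y_1=0$, with small $y_2>0$,
yields $L_d>0$. The choice $l=d$, $y_2=0$ shows that the convex function
$L^d(\alpha,y_1)$ has a local maximum at $y_1=0$, so it is constant near that
point. There is therefore a dominated splitting for all $(\alpha',E')$ close to
$(\alpha,E)$. For rational $\alpha'$ this implies $|\mu_d|>|\mu_{d+1}|$ for all
real $\theta$. Since $|\mu_d\mu_{d+1}|=1$, no eigenvalue lies on the unit
circle. A fixed neighborhood of $E$ thus misses $\sigma_{\alpha'}$, and by
continuity $E\notin\sigma_\alpha$. This proves Eq.~(\ref{lower}).

For the upper bound we use
$\int_{-T}^T\ln|E-\lambda|\,dE=2T\ln T-2T+\pi|{\rm Im}\,\lambda|+O(1/T)$. It
gives
\begin{equation}
\int_{-\infty}^\infty\Delta_q(E)\,dE=\frac{\pi}{q}
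\Bigl\langle\sum_j|{\rm Im}\,\lambda_j|\Bigr\rangle , \label{sumrule}
\end{equation}
where the $\lambda_j$ are the eigenvalues of the Bloch matrix at
$\vec k-i(\delta,\delta)$. For any matrix $B$, reduction to triangular form
shows that $\sum_j|{\rm Im}\,\lambda_j|$ is at most the trace norm
$\|(B-B^\dagger)/2\|_1$. We therefore look for a similarity transformation that
makes the Bloch matrix nearly Hermitian.

To this end we pass to the chiral gauge~\cite{JK},
\begin{equation}
(Uc)_n=e^{i[s+\pi\alpha(n+1/2)]}c_{n+1},\qquad
(Vc)_n=e^{-i[s+\pi\alpha(n+1/2)]}c_{n+1},
\end{equation}
in which the Hamiltonian has the matrix elements
\begin{equation}
H_{n,n+m}=2f_m\cos\bigl(m[s+\pi\alpha(n+m/2)]\bigr). \label{chiral}
\end{equation}
For Harper's equation this chain has arbitrarily weak bonds, a fact exploited in
Refs.~\cite{JK,BJK}. With second harmonics every cut of the chain is crossed by
three bonds, which do not vanish together. The chain can nevertheless be cut,
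because of a hidden Kramers symmetry.

Put $s=s_*=\pi(1-\alpha)/2$. Then $H_{nn'}=2f_m\cos m(\pi/2+\xi)$, with
$m=n'-n$ and $\xi=\pi\alpha(n+n'-1)/2$. We have $f_{-m}=\bar f_m$ and
$\cos m(\pi/2-\xi)=(-1)^m\cos m(\pi/2+\xi)$. Hence $H$ commutes with the
antiunitary operator
\begin{equation}
(Jc)_n=(-1)^n\,\bar c_{1-n},\qquad J^2=-1 ,
\end{equation}
whatever the phases of the $f_m$. If a self-adjoint $B$ commutes with $J$, then
for every vector $c$
\begin{equation}
(c,JBc)=(J^2Bc,Jc)=-(c,JBc)=0 . \label{kramers}
\end{equation}
This is the same algebra that forbids backscattering in systems with symplectic
symmetry~\cite{Ando}. Here it will forbid transmission.

Let $\eta>0$. Since $\alpha$ is irrational, there is an integer $b\geq1$ for
which $|H_{b,b+2}|=2|f_2\cos\pi\alpha(2b+1)|<\eta/8$. Let $H'$ be $H$ with this
bond and its mirror image $(-1-b,1-b)$ removed, so that $\|H-H'\|_1<\eta/2$. In
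$H'$ the segment $\Lambda=[-b,b+1]$ is coupled to the right only through the
site $b+1$, and to the left only through the site $-b$. The restriction
$H_\Lambda$ commutes with $J$, and $J$ exchanges the basis vectors $e_{b+1}$ and
$e_{-b}$ up to sign. By Eq.~(\ref{kramers}), all vectors $H_\Lambda^je_{b+1}$,
$j\geq0$, vanish at the site $-b$. Together with the sites $n>b+1$ they
therefore span an invariant subspace of $H'$. Its orthogonal projection $Q$
satisfies
\begin{equation}
\|[Q,H]\|_1<\eta . \label{cut}
\end{equation}
Moreover, $Q$ differs from the projection $\Theta$ on the sites $n\geq1$ only
within $\Lambda$.

We now keep $Q$ fixed. The commutator has a fixed finite set of nonzero matrix
elements. Hence Eq.~(\ref{cut}) remains true for all frequencies near $\alpha$
and all $s$ in an open arc around $s_*$. Take the frequency $p/q$ and any $s$,
and let $n_i$ be the successive sites at which $s+\pi n_ip/q$ lies in this arc.
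They form a $2q$-periodic set. The rotation by $\pi\alpha$ is minimal, so for
$p/q$ close to $\alpha$ the spacings $\ell_i=n_i-n_{i-1}$ are bounded
independently of $s$ and $p/q$. Let $Q_i$ and $\Theta_i$ be the translates of
$Q$ and $\Theta$ by $n_i$. Let $\hat n$ be the position operator, and let
$\hat n_0$ be multiplication by the largest $n_i$ smaller than $n$. The operator
\begin{equation}
K=\hat n-\hat n_0-\sum_i\ell_i\,(Q_i-\Theta_i)
\end{equation}
is $2q$-periodic, and its norm and range are bounded independently of $s$ and
$p/q$. By construction,
\begin{equation}
[\hat n-K,H]=\sum_i\ell_i\,[Q_i,H],\qquad\|[Q_i,H]\|_1<\eta . \label{comm}
\end{equation}

For a periodic operator $B$, let $\tilde B(\varphi)$ be its restriction to
$2q$-periodic sequences after $B_{n,n+m}$ has been multiplied by
$e^{im\varphi}$. On this ring $U$ and $V$ are fixed matrices multiplied by
$e^{i(\varphi+s)}$ and $e^{i(\varphi-s)}$. Thus $\tilde H(\varphi)$ is the
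direct sum of two Bloch matrices, at $\vec k=(\varphi+s,\varphi-s)$ plus
constant offsets. The shift $\varphi\to\varphi-i\delta$ is the one in
Eq.~(\ref{sumrule}). Expanding in $\delta$, we find
\begin{equation}
e^{\delta\tilde K(\varphi)}\,\tilde H(\varphi-i\delta)\,e^{-\delta\tilde K(\varphi)}
=\tilde H(\varphi)-\delta\,\widetilde{[\hat n-K,H]}(\varphi)+O(\delta^2).
\end{equation}
The remainder is bounded in operator norm uniformly in $s$, $\varphi$, and
$p/q$. The $\ell_i$ add up to $2q$ over one period. For large $q$,
Eq.~(\ref{comm}) therefore bounds the trace norm of the anti-Hermitian part by
$2q(\eta\delta+C_\eta\delta^2)$. We average over $s$ and $\varphi$ and combine
Eqs.~(\ref{lower}) and (\ref{sumrule}) with Fatou's lemma:
\begin{equation}
\delta\,|\sigma_\alpha|\ \leq\ \liminf\int\Delta_q(E)\,dE\ \leq\
\pi(\eta\delta+C_\eta\delta^2).
\end{equation}
Letting first $\delta\to0$ and then $\eta\to0$, we obtain $|\sigma_\alpha|=0$.

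The rest of (A) follows quickly. An isolated point of $\sigma_\alpha$ would have
a spectral projection of positive trace per site, and so would be an eigenvalue
of infinite multiplicity. Since Eq.~(\ref{harper}) has only $2d$ independent
solutions, $\sigma_\alpha$ is a Cantor set. Equation~(\ref{usc}) gives
$|\sigma_{p/q}|\to0$ along every sequence $p/q\to\alpha$. Finally, $D$ has at
most four zeros in $w$, counted with multiplicity. The total variation of all
subbands over one period in $k_2$ is therefore at most $4|\sigma_{p/q}|$. This
means $q^{-1}\sum_j\langle|\partial E_j/\partial k_2|\rangle\leq2|\sigma_{p/q}|/\pi$,
and the same holds for $k_1$. The velocities are bounded by $\max|f'|$, so
${\cal V}(p/q)\to0$.

We now turn to (B) and (C). In the semiclassical picture~\cite{Wilk}, an
electron at a flux close to $p/q$ drifts along the level curves of the subbands,
and open curves should give broad spectrum. We make this precise for the
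recursion (\ref{general}). The use of successive rational approximations and of
nearly diagonal transfer matrices is in the spirit of Ref.~\cite{LastAFK}.

For $\alpha=p/q$ we regard $D$ as a function of $\vartheta=q\theta$ and
$\kappa=\arg w$. We call an energy $E$ {\em open} if the curve $D=0$ on the
$(\vartheta,\kappa)$ torus has exactly two components and
$\partial D/\partial\kappa\neq0$ on it. This property is stable under small
changes of $E$ and of the coefficients. The open energies thus form an open
subset ${\cal O}(\alpha)$ of $\sigma_\alpha$. Choose $p_0$ and $q_0\geq1$ with
$p_0q-pq_0=1$. We claim that
\begin{equation}
\liminf_{N\to\infty}|{\cal O}(\alpha_N)|\ \geq\ |{\cal O}(\alpha)| ,\qquad
\alpha_N=\frac{p_0+Np}{q_0+Nq}. \label{persist}
\end{equation}

Let $E$ lie in a compact interval $I\subset{\cal O}(\alpha)$. The two components
are disjoint simple closed curves along which $\vartheta$ is monotone. Both
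therefore wind $c\geq1$ times in $\vartheta$ and $\nu$ times in $\kappa$, with
$c$ and $\nu$ coprime. The matrix $M(\theta)$ has $2c$ simple eigenvalues
$e^{i\kappa_j(\theta)}$ on the unit circle, $r-c$ eigenvalues outside it, and
$r-c$ inside. When $\theta$ advances by $2\pi/q$, the $e^{i\kappa_j}$ are
permuted in two cycles of length $c$. Since $\partial D/\partial\kappa\neq0$,
$E$ is a simple eigenvalue of the Bloch matrix, with nonzero slope in $\kappa$.
Along a closed line of constant $\vartheta$, equally many eigenvalues cross $E$
upward and downward. Hence $\partial\kappa_j/\partial E$ is positive on one
cycle, labeled $+$, and negative on the other, labeled $-$.

Write $q'=q_0+Nq$ and $\tau=2\pi/q'$. At frequency $\alpha_N$, $q$ steps advance
the phase by $\tau$ modulo $2\pi$, and $N\tau=(2\pi-q_0\tau)/q$. The transfer
matrix over a full period is
\begin{equation}
M'(\theta)=G(\theta+N\tau)\,B(\theta+(N-1)\tau)\cdots B(\theta).
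\end{equation}
Here $B=M+\tau M_1+O(\tau^2)$, with smooth $M_1$, is the $q$-step matrix, and
$G$ is the $q_0$-step matrix. It suffices to consider one period
$0\leq\theta\leq\tau$. All estimates below are uniform in such $\theta$ and in
$E\in I$.

On a neighborhood of $I\times[0,2\pi/q]$ choose a smooth frame $\Omega$ in which
\begin{equation}
\Omega^{-1}M\Omega=M_0={\rm diag}(M_u,e^{i\kappa_1},\dots,e^{i\kappa_{2c}},M_s),
\qquad\|M_u^{-1}\|<1,\quad\|M_s\|<1 .
\end{equation}
The norm bounds are obtained by taking the frame orthonormal for adapted scalar
products in the unstable and stable subspaces. Then
$\Omega(\theta+\tau)^{-1}B(\theta)\Omega(\theta)=M_0+\tau W+O(\tau^2)$ with
smooth $W$. Replacing $\Omega$ by $\Omega(1+\tau\Xi)$ adds $[M_0,\Xi]$ to $W$.
The blocks of $M_0$ have disjoint spectra, so a smooth $\Xi$ makes $W$ block
diagonal. In this frame the closing factor $G$ becomes $G_0+O(\tau)$. Because
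$1/q+q_0p/q$ is an integer, $G_0$ intertwines $M_0(2\pi/q)$ with $M_0(0)$. It
therefore preserves the unstable, central, and stable subspaces, and it permutes
the central axes in the two cycles.

Let $B_n$ be $M_0+\tau W$ at $\theta+n\tau$. Let $Z=G_0B_{N-1}\cdots B_0$, with
unstable, central, and stable blocks $Z_u$, $Z_c$, $Z_s$. Every exterior power
of $B_n$, divided by the determinant of its unstable block, has norm at most
$1+O(\tau)$. An error $O(\tau^2)$ in $B_n$ changes this quotient by $O(\tau^2)$.
There are $N=O(1/\tau)$ factors, so the exterior powers of $Z$ and of the
conjugated $M'$ differ by $O(\tau)|\det Z_u|$. Their traces are the coefficients
of the characteristic polynomials. Since $Z_u^{-1}$ and $Z_s$ are exponentially
small, we obtain, coefficient by coefficient,
\begin{equation}
\frac{\det(w-M')}{\det(-Z_u)}=w^{r-c}\,(w^c-\zeta_+)(w^c-\zeta_-)+O(\tau).
\label{charpol}
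\end{equation}
Here $\zeta_\pm$ is the product of the entries of $Z_c$ along the cycle $\pm$.
The trapezoidal rule gives
\begin{equation}
\sum_{n=0}^{N-1}\kappa_j(\theta+n\tau)=\frac1\tau\int_0^{2\pi/q}\kappa_j
+\Bigl(\frac\theta\tau-\frac12\Bigr)\Bigl[\kappa_j\Bigl(\frac{2\pi}q\Bigr)-\kappa_j(0)\Bigr]
-\frac{q_0}{q}\,\kappa_j\Bigl(\frac{2\pi}q\Bigr)+O(\tau).
\end{equation}
The square brackets add up to $2\pi\nu$ over each cycle. The factors
$1+\tau W_{jj}e^{-i\kappa_j}$ multiply to
$\exp\int_0^{2\pi/q} W_{jj}e^{-i\kappa_j}+O(\tau)$. Thus
\begin{equation}
\zeta_\pm=\rho_\pm(E)\,\exp\bigl[iS_\pm(E)/\tau+i\nu q'\theta\bigr]\,[1+O(\tau)],
\qquad S_\pm=\sum_{j\in\pm}\int_0^{2\pi/q}\kappa_j , \label{zeta}
\end{equation}
where $\rho_\pm$ is continuous, nonzero, and independent of $N$ and $\theta$.

Fix a small $\eta>0$. Discard the energies for which
$\arg(\rho_+/\rho_-)+(S_+-S_-)/\tau$ is within $\eta$ of a multiple of $2\pi$.
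Since $S_+-S_-$ has a positive derivative, their measure tends to $\eta|I|/\pi$.
For the remaining energies, the $2c$ nonzero roots of the leading term in
Eq.~(\ref{charpol}) lie in a fixed annulus and have uniformly separated
arguments. By Rouch\'e's theorem each of them is within $o(1)$ of exactly one
eigenvalue of $M'$, and the other eigenvalues tend to $0$ or $\infty$. The
symmetry $w\to1/\bar w$ preserves arguments, so it fixes each of these $2c$
eigenvalues. They are therefore simple and lie on the unit circle. As $q'\theta$
runs from $0$ to $2\pi$, Eq.~(\ref{zeta}) rotates each group of $c$ roots by
$2\pi\nu/c$. This is a cyclic permutation, since $c$ and $\nu$ are coprime. The
new curve thus has two components, and $E\in{\cal O}(\alpha_N)$ for large $N$.
Letting $\eta\to0$ and exhausting ${\cal O}(\alpha)$ by compact intervals proves
Eq.~(\ref{persist}).

It follows that {\em a single open energy at $\alpha=1/2$ makes $H$ ballistic.}
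Indeed, the rationals with $|{\cal O}(p/q)|>|{\cal O}(1/2)|/2$ include $1/2$,
and by Eq.~(\ref{persist}) none of them is isolated. At each of them
$|\sigma_{p/q}|\geq|{\cal O}|$, and the total variation of the subbands over one
period in $\kappa$ is at least $2|{\cal O}|$. We will use lines of constant
$\vartheta$ that have direction $(0,1)$ or $(1,2)$ in the $\vec k$ plane. For
these, the Cauchy--Schwarz inequality gives ${\cal V}\geq|{\cal O}|^2/5\pi^2$.

It remains to find open energies at $\alpha=1/2$. There $\hat U$ and $\hat V$
are anticommuting Pauli matrices, so that
\begin{equation}
D=[E-f_e(k_1)-g_e(k_2)]^2-f_o(k_1)^2-g_o(k_2)^2 . \label{half}
\end{equation}
The subscripts denote the sums of the even and of the odd harmonics. We put
$X=2k_1$ and $Y=2k_2$.

Let us first consider (B). If $\chi_x\equiv\pm\chi_y\pmod\pi$, then (A) applies.
Otherwise $\cos2\chi_x\neq\cos2\chi_y$, and after exchanging $f$ and $g$ if
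necessary we have $\cos2\chi_y>\cos2\chi_x$. In the gauge (\ref{harper}),
$\vartheta=X$ and $\kappa=Y$, and
\begin{equation}
D=[E-2t\cos(X+2\chi_x)-2t\cos(Y+2\chi_y)]^2-4-2\cos X-2\cos Y .
\end{equation}
For $(t,E)$ near $(0,2)$ this is a small perturbation of $-2(\cos X+\cos Y)$,
uniformly in the phases. As a function of $Y$ it has only two critical points.
Hence $E$ is open if $\max_X\min_YD<0<\min_X\max_YD$. These two numbers are the
values of $D$ at the saddles near $(\pi,0)$ and $(0,\pi)$. Both increase with
$E$, and they vanish at energies $E_1$ and $E_2$, respectively. Every $E$ with
$E_2<E<E_1$ is therefore open.

To first order, $E_1=2+2t(\cos2\chi_y-\cos2\chi_x)$, and $E_2$ is $E_1$ with the
two phases exchanged. The difference $E_1-E_2$ is real analytic, and it is even
and $\pi$-periodic in each phase. It is thus a smooth function of $t$,
$\cos2\chi_x$, and $\cos2\chi_y$. It vanishes at $t=0$ and whenever the two
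cosines agree, so that
\begin{equation}
E_1-E_2=4t\,(\cos2\chi_y-\cos2\chi_x)\,[1+O(t)]
\end{equation}
uniformly in the phases. This is positive for $0<t<t_0$, which proves (B).

The case $\chi_x=\pi/2$, $\chi_y=0$ has a further consequence. Here
$f(x)=-g(x+\pi)$, and $H$ is equivalent to $g(V)-g(U)$. The square
$[g(V)-g(U)]^2$ is invariant under the quarter turn $(U,V)\to(V,U^{-1})$ and
under the reflections. Its spectrum has positive measure whenever that of $H$
has. Thus even the full point group of the square does not force a finite-range
Hamiltonian to be critical at irrational flux.

We now prove (C). The open curves will run along a diagonal, and we use a
sheared gauge. Let $T$ be the shift, and take $U=T$ and
$V=e^{-i(\theta+2\pi\alpha\hat n)}T^2$. Then $H$ has the form (\ref{general})
with $r=6$ and $|h_6|=|f_3|\neq0$. At $\alpha=1/2$ we have $X=\kappa$ and
$Y=2\kappa-\vartheta$, so that $\partial_\kappa=\partial_X+2\partial_Y$. We
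insert Eq.~(\ref{cubic}) and $E=7/2$ into Eq.~(\ref{half}). With $u=\cos X$ and
$v=\cos Y$ the result is
\begin{equation}
D=2uv+F(X)+F(Y),\qquad
F(X)=\frac{u^2(3+u)}{32}-\varepsilon u\Bigl(\frac72-\frac u4\Bigr)\sin X
-\frac{\varepsilon^2}{2}u^2(1+u).
\end{equation}

Take first $\varepsilon=0$. On $D=0$ we have $2|uv|\leq(u^2+v^2)/8$. If
$|u|\leq|v|$, this gives $|u|\leq|v|/8$, and then
\begin{equation}
|\partial_XD|\geq1.9\,|v|,\qquad|\partial_YD|\leq0.6\,|v| .
\end{equation}
The same holds with the variables exchanged. Hence $\partial_\kappa D\neq0$ on
$D=0$, except at the four nodes $X,Y=\pm\pi/2$. For each $v\neq0$, $D$ is
monotone in $u$ and changes sign on the interval $|u|\leq|v|/8$. The zero set
therefore consists of two curves that wind once in $Y$ and two that wind once in
$X$, crossing at the nodes. We orient them by increasing $\vartheta=2X-Y$. Their
total winding in $(X,Y)$ is then $(2,-2)$.

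Near a node, let $s_X,s_Y=\pm1$ be the values of $\sin X$ and $\sin Y$ at the
node. Up to terms of third order in $(u,v,\varepsilon)$,
\begin{equation}
D=2uv+\tfrac3{32}(u^2+v^2)-\tfrac72\,\varepsilon\,(s_Xu+s_Yv).
\end{equation}
The node becomes a saddle point, at which
\begin{equation}
\begin{array}{lll}
D=-\frac{28}{5}\varepsilon^2+O(\varepsilon^3),\quad&
\partial_\kappa^2D=\frac{15}{16}+8+O(\varepsilon)\quad&\mbox{if }s_Xs_Y=1,\\[4pt]
D=+\frac{196}{29}\varepsilon^2+O(\varepsilon^3),&
\partial_\kappa^2D=\frac{15}{16}-8+O(\varepsilon)&\mbox{if }s_Xs_Y=-1.
\end{array}
\end{equation}
In a small disk around the node, independent of $\varepsilon$, the equation
$\partial_\kappa D=0$ defines a smooth curve through the saddle. The Hessian is
indefinite, so along this curve $D$ is maximal at the saddle in the first case
and minimal in the second. In both cases $D$ has no zero on this curve.

For small $\varepsilon\neq0$ we thus have $\partial_\kappa D\neq0$ on the whole
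curve $D=0$. Its components are disjoint simple closed curves along which
$\vartheta$ increases, so they all have the same primitive winding. Outside the
four disks the curve is a small deformation of the one at $\varepsilon=0$, so
the total winding is still $(2,-2)$. Hence there are exactly two components,
each of winding $(1,-1)$. The energy $7/2$ is open, and it stays open under
small changes of $f$. This proves (C).

We add a remark on the spectrum for $\Delta\chi=\pi/4$, which GPG describe as
only approximately symmetric about zero energy. For this phase
$f(\pi-x)=-f(x)$, and the automorphism $(U,V)\to(-U^{-1},-V^{-1})$ maps $H$ to
$-H$. The symmetry of $\sigma_\alpha$ is therefore exact, at every flux.

In summary, the suppression of the subband velocities expected by GPG holds for
their square-symmetric model at every amplitude and phase, and near every
irrational flux. It rests on two properties that are special to two harmonics:
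the absence of mixed terms in Eq.~(\ref{chambers}), and the possibility of
cutting the chain by combining the Kramers symmetry with weak second-neighbor
bonds. Unequal phases along the two axes, or a third harmonic, can restore a
finite total band width. Our argument gives no rate for the decay in (A), and we
have not shown that the irrational fluxes found in (B) and (C) have positive
Lebesgue measure. As in Ref.~\cite{GPG}, the coupling of different Landau levels
has been neglected.

\end{document}
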